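\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\DeclareMathOperator{\diverg}{div}

\title{The critical field of a type-I superconducting plate\\ and the end of the intermediate state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional Ginzburg-Landau energy of a thick plate in a perpendicular field, for any fixed Ginzburg-Landau parameter $\kappa<1/\sqrt2$. We prove that the normal state stops being the ground state at the field $H_c(1-(C_*+o(1))(\eps^2|\log\eps|)^{1/3})$. Here $H_c$ is the thermodynamic critical field, $\eps$ is the ratio of the wall parameter to the half-thickness, and $C_*\approx1.159$ is explicit. We also find in closed form the cross-section profile of the superconducting needles which appear at this field. For all lower fields tending to $H_c$, we obtain the sharp asymptotics of the ground state energy in terms of a convex one-dimensional problem.
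\end{abstract}
\noindent
{\footnotesize \textbf{AMS-Subject Classification}. 35Q56, 49J45, 49S05, 82D55}

\section{Introduction}
In the Ginzburg-Landau theory, a superconductor is of type I when its parameter $\kappa$ is smaller than $1/\sqrt2$. A wall between the normal and the superconducting phase then has a positive energy, and in the bulk the two phases coexist at a single field $H_c$. A plate in a perpendicular field $b<H_c$ cannot expel the magnetic flux, so it breaks up into domains of both phases. This is the intermediate state. Landau described it by branched laminae \cite{landau} and Andrew by threads \cite{andrew}; see also \cite{DG,tinkham}. Since the domains cost energy, the intermediate state disappears slightly below $H_c$, and it is a classical question to find at which field this happens. Laminar models predict a relative shift of the order of the inverse square root of the thickness \cite{tinkham}. In contrast with the upper critical fields of type-II materials \cite{FH}, the answer is not given by a linear problem, because the normal state is still linearly stable at that field.

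The rigorous theory began with a simplified model with sharp interfaces. For this model, Choksi, Conti, Kohn and Otto \cite{CKO,CCKO} determined the ground state energy up to multiplicative constants and found five regimes. The last two describe the destruction of the intermediate state: one consists of thin superconducting tunnels, and the other is entirely normal. For the Ginzburg-Landau functional itself, the published results concern the opposite end of the phase diagram. Conti, Otto and Serfaty \cite{COS} proved the scaling law in weak fields, and Conti, Goldman, Otto and Serfaty \cite{CGOS} derived a branched transport limit when both the field and $\kappa$ vanish. Cosenza, Goldman and Zilio \cite{CGZ} then asked what happens when neither of them vanishes. They treated the two-dimensional functional and proved that it $\Gamma$-converges to a multiple of the perimeter.

The goal of this paper is to answer this question in three dimensions, with sharp constants, for every $\kappa<1/\sqrt2$ and all fields close to $H_c$. Let $\T_L=(\R/L\Z)^2$ and $\Omega=\T_L\times(-T,T)$, with $L\ge T$. The functional is
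\begin{equation}\label{e:GL}
GL(u,A)=\int_\Omega|\nabla_Au|^2+\frac{\kappa^2}{2}(1-|u|^2)^2\,dx+\int_{\T_L\times\R}|B-be_3|^2\,dx,
\end{equation}
where $\nabla_Au=\nabla u-iAu$, $B=\nabla\times A$ and $b\ge0$ (see Section \ref{sec:model} for the admissible class). A configuration is \emph{normal} if $u=0$ and $B=be_3$. Let $\sigma=\sigma(\kappa)>0$ be the energy \eqref{e:sigma} of the one-dimensional wall, and set
\[
H_c=\frac{\kappa}{\sqrt2},\qquad \eps=\frac{\sigma}{H_c^2T},\qquad b=(1-\delta)H_c .
\]
Let $\tau_*\approx1.9732$ be the only solution in $(\pi/2,\pi)$ of $\sin3\tau=3\tau\cos^3\tau$, and let
\[
p_*=(\tau_*-\tan\tau_*)^{2/3}\approx2.654,\qquad C_*=12^{-1/3}p_*\approx1.159 .
\]
Our first result determines the critical field.

\begin{theorem}\label{th:field}
Let $\kappa\in(0,1/\sqrt2)$ and $\gamma>0$. There is $T_0$ such that the following holds for all $L\ge T\ge T_0$ and $b\ge0$.
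\begin{enumerate}
\item If $\delta\le(C_*-\gamma)(\eps^2|\log\eps|)^{1/3}$, the normal configurations are the only minimizers of $GL$.
\item If $\delta\ge(C_*+\gamma)(\eps^2|\log\eps|)^{1/3}$, the normal configurations are not minimizers.
\end{enumerate}
\end{theorem}

To describe the energy below this field, we remove the bulk term and define $\F$ by
\[
GL(u,A)=(2H_cb-b^2)|\Omega|+H_c^2L^2T\,\F(u,A).
\]
Normal configurations have $\F=2\delta^2$. For small $\eps,\delta>0$ we put
\begin{equation}\label{e:scales}
\Lambda=\log\frac1{\delta+\eps^{2/3}},\qquad \eta=(\eps^2\Lambda)^{1/3},\qquad r_0=2\Big(\frac\eps\Lambda\Big)^{1/3},\qquad \mu=\frac\delta\eta .
\end{equation}
The limit model is a gas of vertical superconducting needles of radius comparable to $Tr_0$. A needle is described by the rescaled area $a(z)$ of its cross-section at height $Tz$, with $z\in I=(-1,1)$. Its cost is
\[
\Cc(a)=\int_I\sqrt a+\dot a^2\,dz .
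\]
The first term is the energy of the wall. The second one is the energy of the horizontal field which the needle creates when its section varies. The reduced energy is
\begin{equation}\label{e:g}
g(\mu)=\inf\Big\{\sum_in_i\Cc(a_i)+\mu\int_I\Big(\sum_in_ia_i-1\Big)^2dz\Big\},
\end{equation}
where the infimum is over finite, possibly empty, families of densities $n_i>0$ and profiles $0\le a_i\in C_c^\infty(I)$. We show in Section \ref{sec:g} that $g$ is concave and nondecreasing, that $g(\mu)=2\mu$ exactly when $\mu\le p_*/2$, and that $g(\infty)=\lim_{\mu\to\infty}g(\mu)$ is finite. Along minimizing sequences, $\sum_in_ia_i$ converges in $L^2(I)$ to a uniquely determined function $\psi_\mu$. We set $\psi_\infty=1$.

\begin{theorem}\label{th:energy}
Let $\kappa\in(0,1/\sqrt2)$, and consider any sequence of parameters with $L\ge T\to\infty$ and $0<\delta\to0$. Then
\[
\inf\F=(1+o(1))\,\delta\eta\,g(\delta/\eta).
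\]
If moreover $\mu\to\mu_\infty\in(0,\infty]$ and $\F(u,A)=(1+o(1))\inf\F$, then
\[
\frac1{\delta L^2}\int_{\T_L}|u(x',Tz)|^2\,dx'\longrightarrow\psi_{\mu_\infty}(z)\qquad\text{in }L^1(I).
\]
\end{theorem}

At the critical field a single profile is selected. It is the function $a_*$ given in parametric form by the trochoid
\begin{equation}\label{e:astar}
\sqrt{a_*}=\frac{\cos\tau-\cos\tau_*}{2p_*|\cos\tau_*|},\qquad z=\frac{\sin\tau-\tau\cos\tau_*}{\sin\tau_*-\tau_*\cos\tau_*},\qquad|\tau|\le\tau_* .
\end{equation}

\begin{theorem}\label{th:shape}
In the setting of Theorem \ref{th:energy}, assume that $\mu\to p_*/2$. Let $(u,A)$ satisfy $u\not\equiv0$ and $\F(u,A)\le2\delta^2$. Then there are radii $R$ with $r_0\ll R\ll1$ such that the functions
\[
\hat a_{x'}(z)=\frac1{\pi(Tr_0)^2}\int_{|y'-x'|<TR}|u(y',Tz)|^2\,dy'
\]
satisfy
\[
\int_{\T_L}\min\big\{\|\hat a_{x'}\|_{L^1(I)},\|\hat a_{x'}-a_*\|_{L^1(I)}\big\}\,dx'=o(1)\int_{\T_L}\|\hat a_{x'}\|_{L^1(I)}\,dx' .
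\]
\end{theorem}

In other words, up to a negligible part of the superconducting volume, a thin vertical cylinder is either empty or contains the profile $a_*$.

\begin{remark}
For $\eta\ll\delta\ll1$, Theorem \ref{th:energy} gives $\inf\F=(g(\infty)+o(1))\,\delta|\log\delta|^{1/3}\eps^{2/3}$. This order of magnitude, and its crossover to $\delta^2$, are those found in \cite{CKO,CCKO} for the sharp interface model. To our knowledge, these laws had not been derived from \eqref{e:GL}, and the constants, the reduced problem and the profile were not known for either model. We do not have a closed formula for $g(\mu)$ when $\mu>p_*/2$.
\end{remark}

\begin{remark}
Problem \eqref{e:g} plays near $H_c$ the role which the branched transport functional of \cite{CGOS} plays in weak fields. The mechanism is different. The needles neither move nor branch, and they exchange area through the surrounding normal phase.
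\end{remark}

Let us comment on the proof. The lower bound has two steps. We first bound the energy of each horizontal slice by $\sigma$ times a perimeter, while keeping the magnetic terms at full strength. This requires the one-dimensional wall to be optimal among two-dimensional ones, a property conjectured in \cite{CGZ}. We prove the quantitative form that we need by a nonlinear version of Bogomol'nyi's argument \cite{bogo}, whose linear version is the starting point of \cite{COS,CGOS,CGZ}.

The second step reduces the three-dimensional problem to \eqref{e:g}, without any information on the geometry of the domains. We treat the content of \emph{every} vertical cylinder of radius $R$ as one needle, and we average a one-dimensional inequality over the axis of the cylinder. The horizontal field energy controls the integral of the resulting kinetic terms against $dR/R$, with the exact constant. This is a version of the decomposition of Fefferman and de la Llave \cite{FdL}. Selecting a good radius then produces the logarithm.

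For the upper bound we superpose lattices of needles, which refine towards the faces of the plate like the tunnels of \cite{CKO}. The needles are simply connected, so the flux does not have to be quantized.

The paper is organized as follows. Section \ref{sec:prel} contains the notation and the properties of the one-dimensional wall. Section \ref{sec:apriori} contains the estimate on slices, and Section \ref{sec:g} the study of $g$. The lower and upper bounds are proved in Sections \ref{sec:lower} and \ref{sec:upper}.

\section{Preliminaries}\label{sec:prel}
\subsection{Notation}
We write $x=(x',z)$ for points and $v=(v',v_3)$ for vectors. A dot denotes a derivative in $z$. We let $D_R(x')$ be the horizontal disc of center $x'$ and radius $R$, $S_z$ the slice of a set $S$ at height $z$, and $P$ the perimeter in a two-dimensional torus. The parameter $\kappa$ is fixed, and all constants may depend on it. We use
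\[
V(s)=H_c^2(1-s^2)^2,\qquad W(s)=s^2(1-s^2)^2,
\]
and the following consequence of \eqref{e:scales}:
\begin{equation}\label{e:relations}
\frac{2\eps}{r_0}=\frac{\Lambda r_0^2}{4}=\eta .
\end{equation}
We omit the index of sequences of parameters, and we do not relabel subsequences.

\subsection{The 3D model}\label{sec:model}
A pair $(u,A)$ is admissible if $u\in H^1_{\rm loc}(\R^2\times[-T,T];\mathbb C)$, $A\in H^1_{\rm loc}(\R^3;\R^3)$, $|u|\le1$, and the observables
\[
\rho=|u|,\qquad j=\operatorname{Im}(\bar u\nabla_Au),\qquad B=\nabla\times A
\]
are $L\Z^2$-periodic in $x'$. The condition $|u|\le1$ is harmless, since truncation lowers the energy. Almost everywhere, $|\nabla_Au|^2$ equals $|\nabla\rho|^2+|j|^2/\rho^2$ on $\{\rho>0\}$ and vanishes on $\{\rho=0\}$. In particular it is periodic. We only consider configurations of finite energy. As $\diverg B=0$, they satisfy $\int_{\T_L}B_3(x',z)\,dx'=bL^2$ for a.e.\ $z$. Expanding $(B_3-b)^2$ as in \cite{COS}, we get
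\begin{equation}\label{e:split}
H_c^2L^2T\,\F=\int_\Omega e+|(\nabla_Au)_3|^2\,dx+\int_{\T_L\times\R}|B'|^2\,dx+\int_{|z|>T}(B_3-b)^2\,dx,
\end{equation}
where
\[
e=|(\nabla_Au)'|^2+V(\rho)+B_3^2-2H_cB_3 .
\]

\subsection{The one-dimensional wall}
By Chapman, Howison, McLeod and Ockendon \cite{CHMO}, the system
\[
\rho_0''=\rho_0Q_0^2-\kappa^2\rho_0(1-\rho_0^2),\qquad Q_0''=\rho_0^2Q_0
\]
has a solution on $\R$ with monotone components, $0<\rho_0<1$ and $Q_0>0$, such that $(\rho_0,Q_0)\to(1,0)$ at $-\infty$ and $(\rho_0,Q_0')\to(0,H_c)$ at $+\infty$. The convergence at $-\infty$ is exponential, because the equilibrium is hyperbolic. Near $+\infty$ we have $\rho_0''\ge\rho_0$. Hence $\rho_0$, $\rho_0'$ and $H_c-Q_0'$ decay exponentially, and $Q_0(s)-H_cs$ converges exponentially fast. We define
\begin{equation}\label{e:sigma}
\sigma=E(\rho_0,Q_0),\qquad E(\rho,Q)=\int_\R\rho'^2+\rho^2Q^2+V(\rho)+Q'^2-2H_cQ'\,ds .
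\end{equation}
Cutting off the tails and translating, we find for each $\gamma>0$ a width $w$ and a smooth pair $(\hat\rho,\hat Q)$ with $0\le\hat\rho\le1$ and
\begin{equation}\label{e:cutwall}
(\hat\rho,\hat Q)=(1,0)\text{ on }(-\infty,-w],\quad(\hat\rho,\hat Q')=(0,H_c)\text{ on }[0,\infty),\quad E(\hat\rho,\hat Q)\le\sigma+\gamma .
\end{equation}

\begin{lemma}\label{lem:wall}
There is $h_0\in C([0,1])\cap C^1(0,1)$ with $h_0(0)=H_c$ such that, for $0<s<1$,
\[
-s<h_0'(s)<0,\qquad0<h_0(s)<H_c(1-s^2).
\]
Moreover $\sigma=\int_0^1\varsigma(s)\,ds>0$, where $\varsigma=2\big[(1-h_0'^2/s^2)(V-h_0^2)\big]^{1/2}$.
\end{lemma}
\begin{proof}
We drop the index in $\rho_0$ and $Q_0$. Note that $Q'>0$. Let $Z=H_c(1-\rho^2)-Q'$. The system has the first integral
\begin{equation}\label{e:first}
\rho'^2-\rho^2Q^2=V(\rho)-Q'^2=Z\,\big(H_c(1-\rho^2)+Q'\big).
\end{equation}
Differentiating $Z'/\rho^2=-2H_c\rho'/\rho-Q$ and using \eqref{e:first}, we obtain
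\[
\Big(\frac{Z'}{\rho^2}\Big)'=\Big(1+2H_c\frac{H_c(1-\rho^2)+Q'}{\rho^2}\Big)Z-(1-2\kappa^2)H_c(1-\rho^2).
\]
Since $2\kappa^2<1$, the function $Z$ cannot have a nonpositive minimum. As $Z(\pm\infty)=0$, we get $Z>0$, and then $-\rho'>\rho Q$ by \eqref{e:first}.

Define $h_0$ by $h_0(\rho)=Q'$. Then $h_0'(\rho)=\rho^2Q/\rho'$, which gives the stated bounds, and $\varsigma(\rho)|\rho'|=2(V-Q'^2)$. An integration by parts gives $\int\rho^2Q^2=\int Q'(H_c-Q')$. Therefore
\[
\sigma=\int_\R\rho'^2-\rho^2Q^2+V-Q'^2\,ds=2\int_\R V-Q'^2\,ds=\int_0^1\varsigma\,ds.\qedhere
\]
\end{proof}

\section{A priori estimates}\label{sec:apriori}
The goal of this section is to bound $\F$ from below by a sharp interface energy. In the statement below and in Section \ref{sec:lower}, lengths are measured in units of $T$. We set $\ell=L/T\ge1$ and define on $\T_\ell\times\R$
\[
Y(x)=\frac{B(Tx)-be_3}{H_c},\qquad\rho(x)=|u(Tx)|,
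\]
with $\rho=0$ for $|z|>1$. The field $Y$ is divergence free, and $Y_3$ has zero mean on slices. Integrals without a domain are over $\T_\ell\times\R$, and $W$ stands for $W(\rho)$.

\begin{proposition}\label{prop:slice}
For every $\gamma\in(0,1)$ there is $c_\gamma>0$ with the following property. For all $L,T,b$ and every admissible $(u,A)$, there are a set $S\subset\T_\ell\times I$ and a function $m$, with $\rho^2\le m\le1$ and $m=0$ for $|z|>1$, such that
\begin{equation}\label{e:apriori}
\ell^2(\F-2\delta^2)\ge(1-\gamma)\eps\int_IP(S_z)\,dz+c_\gamma\int W+\int\big(|Y'|^2+(Y_3+m)^2\big)-2\delta\int m .
\end{equation}
Moreover, $\chi=\chi_S$ satisfies for all $\theta\in(0,1)$
\begin{equation}\label{e:mchi}
c_\gamma(m-\chi)^2\le W,\qquad|m-\chi|+|m-\rho^2|\le\theta m+\frac{W}{c_\gamma\theta}.
\end{equation}
\end{proposition}
\begin{proof}
We first work on a slice $\T_L\times\{z\}$, in the original variables. If $\zeta\in C^1([0,1])$ vanishes near $0$, then
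\[
\nabla'\times\Big(\zeta(\rho)\frac{j'}{\rho^2}\Big)=\zeta'(\rho)\frac{\nabla'\rho\times j'}{\rho^2}-\zeta(\rho)B_3
\]
in the sense of distributions. For smooth fields this is the identity $\nabla'\times(j'/\rho^2)=-B_3$, and the general case follows by mollification. Integrating over the slice and using Young's inequality, we find
\[
2\int_{\T_L}\zeta(\rho)B_3\le\int_{\{\rho>0\}}\frac{\zeta'(\rho)^2}{\rho^2}|\nabla'\rho|^2+\frac{|j'|^2}{\rho^2}.
\]
By cutting off $\zeta'$ near $0$ and $1$, this extends to $\zeta=H_c-h$ for any $h\in C([0,1])\cap C^1(0,1)$ with $h(0)=H_c$ and $|h'(s)|\le s$. For such $h$ we deduce
\begin{equation}\label{e:calib}
\int_{\T_L}e\ge\int_{\T_L}\Big(1-\frac{h'(\rho)^2}{\rho^2}\Big)|\nabla'\rho|^2+V(\rho)-h(\rho)^2+(B_3-h(\rho))^2 .
\end{equation}

Fix $c\in(0,1)$ with $2H_c(1+c)\le1$, and let $h_1(s)=H_c(1-s^2)(1-cs^2)$. Then $|h_1'|\le s$ and $V-h_1^2\ge cH_c^2W$. We apply \eqref{e:calib} to $h=(1-\gamma/2)h_0+(\gamma/2)h_1$. The expressions $1-h'^2/s^2$ and $V-h^2$ are concave in $h$, so that
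\[
\int_{\T_L}e\ge\Big(1-\frac\gamma2\Big)\int_{\T_L}\varsigma(\rho)|\nabla'\rho|+\frac{c\gamma}2H_c^2\int_{\T_L}W+\int_{\T_L}(B_3-h(\rho))^2 .
\]
Choose $s_0>0$ with $\int_{s_0}^{1-s_0}\varsigma\ge(1-\gamma/2)\sigma$. We integrate in $z$ and use the coarea formula. This gives a level $s\in[s_0,1-s_0]$ such that the first term controls $(1-\gamma)\sigma\int P(S_z)\,dz$ for $S=\{\rho>s\}$.

Let $m=1-h(\rho)/H_c$, so that $\rho^2\le m\le\min\{1,\rho^2/(2H_c)\}$. After rescaling, $(B_3-h(\rho))/H_c=Y_3+m-\delta$ for $|z|<1$. We insert these bounds in \eqref{e:split} and expand the square. Since $Y_3$ has zero mean on slices, we obtain \eqref{e:apriori}.

It remains to prove \eqref{e:mchi}. Outside $S$ we have $\rho\le1-s_0$, hence $m\le C_\gamma W$. In $S$ we have $|m-\chi|+|m-\rho^2|=1-\rho^2$ and $(1-\rho^2)^2\le W/s_0^2$. Finally, $1-\rho^2\le\theta m$ if $1-\rho^2\le\theta/2$, and $1-\rho^2\le2(1-\rho^2)^2/\theta$ otherwise.
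\end{proof}

\section{Characterization of $g$}\label{sec:g}
In this section we study the reduced problem. We often use that $\Cc$ is invariant under translations, and that $a^\lambda=\lambda^{4/3}a(\cdot/\lambda)$ satisfies
\begin{equation}\label{e:scaling}
\Cc(a^\lambda)=\lambda^{5/3}\Cc(a),\qquad\int a^\lambda=\lambda^{7/3}\int a .
\end{equation}

\subsection{Duality}
For $\psi\in L^2(I)$, let $J_0(\psi)\in[0,\infty]$ be the infimum of $\sum_in_i\Cc(a_i)$ over the families in \eqref{e:g} such that $\sum_in_ia_i=\psi$. The functional $J_0$ is subadditive and positively homogeneous. Its lower semicontinuous envelope $J$ in $L^2(I)$ is therefore the support function of
\[
\Pp=\Big\{p\in L^2(I):\ \int_Ipa\le\Cc(a)\ \text{ for all }0\le a\in H^1_0(I)\Big\}.
\]
Here we used that smooth profiles are dense and that $\Cc$ is continuous on the nonnegative functions of $H^1_0(I)$.

It follows that $g(\mu)=\min_\psi J(\psi)+\mu\|\psi-1\|_{L^2}^2$. By uniform convexity, the minimizer $\psi_\mu$ is unique and minimizing sequences converge to it. The optimality condition states that $p_\mu=2\mu(1-\psi_\mu)$ belongs to $\Pp$ and that $J(\psi_\mu)=\int p_\mu\psi_\mu$. Hence
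\begin{equation}\label{e:dual}
g(\mu)=\max_{p\in\Pp}\int_Ip-\frac{p^2}{4\mu}\,dz,\qquad g(\infty)=\sup_{p\in\Pp}\int_Ip\,dz=J(1),
\end{equation}
and the maximum is attained at $p_\mu$. By \eqref{e:g}, the function $g$ is concave and nondecreasing.

Bounded functions are dense in $\Pp$. Indeed, if $p\in\Pp$ and $\lambda<1$, then by \eqref{e:scaling} all small translates of $\lambda^{2/3}p(\lambda\,\cdot)$ belong to $\Pp$. So do its mollifications.

In the lower bound, the area of a section and the flux which it expels will only be close in $L^2$. We thus need a relaxed cost. For $K\ge1$, $\tilde a\in H^1(\R)$ and $0\le a\in L^2(\R)$ vanishing outside $I$, we set
\[
\Cc_K(a,\tilde a)=\int_I\sqrt a\,dz+\int_\R\dot{\tilde a}^2+K(a-\tilde a)^2\,dz .
\]

\begin{lemma}\label{lem:compact}
Let $K_k\to\infty$ and $a_k\ne0$, and assume that $\Cc_{K_k}(a_k,\tilde a_k)\le C\int a_k$. Then a subsequence of $a_k$ converges in $L^2$ to some $0\le a\in H^1_0(I)$, with $a\ne0$ and $\Cc(a)\le\liminf\Cc_{K_k}(a_k,\tilde a_k)$.

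In particular, for every bounded $p\in\Pp$ and every $\gamma>0$, all sufficiently large $K$ satisfy
\begin{equation}\label{e:relaxed}
\Cc_K(a,\tilde a)\ge\int_I(p-\gamma)a\,dz\qquad\text{for all }a,\tilde a .
\end{equation}
\end{lemma}
\begin{proof}
Let $E_k=\int\dot{\tilde a}_k^2+K_k(a_k-\tilde a_k)^2$. Since $a_k=0$ outside $I$, the functions $\tilde a_k/\sqrt{E_k}$ are bounded in $H^1(-2,2)$. Up to a subsequence, $a_k/\sqrt{E_k}$ therefore converges in $L^2$ to some $\bar a\in H^1_0(I)$.

By H\"older's inequality, $\int a_k\le(\int\sqrt{a_k})^{2/3}(\int a_k^2)^{1/3}$. With the assumption, this gives $\int a_k\lesssim\int a_k^2$. Hence
\[
E_k\lesssim\int a_k\lesssim\int a_k^2\lesssim E_k .
\]
It follows that $\bar a\neq0$. Then $\int a_k$ is comparable both to $E_k$ and to $\sqrt{E_k}$, so $E_k$ stays away from $0$ and $\infty$. The first claim follows by lower semicontinuity.

If \eqref{e:relaxed} failed along $K_k\to\infty$, the limit would satisfy $\Cc(a)\le\int(p-\gamma)a$ with $a\ne0$. This contradicts $p\in\Pp$.
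\end{proof}

\subsection{The threshold}
\begin{proposition}\label{prop:threshold}
The minimum of $\Cc(a)/\int a$ over $0\le a\in H^1_0(I)\setminus\{0\}$ equals $p_*$, and $a_*$ is the only minimizer. Consequently $g(\mu)=2\mu$ for $\mu\le p_*/2$, and $g(\mu)<2\mu$ for $\mu>p_*/2$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:compact} with $\tilde a_k=a_k$, there is a minimizer $a$. Call $p>0$ the minimum. The restriction of $a$ to a component of $\{a>0\}$ is again a minimizer. By \eqref{e:scaling} this component must be $I$. Thus $2\ddot a=1/(2\sqrt a)-p$ in $I$, and there is a constant $E$ such that
\[
\dot a^2=E+\sqrt a-pa .
\]
Minimality with respect to multiples of $a$ gives
\[
p\int a=\int\sqrt a+\int\dot a^2=\frac12\int\sqrt a+2\int\dot a^2 .
\]
Together with the first integral, this implies $\int\sqrt a=2\int\dot a^2=2E$. In particular $E>0$.

Let $y=\sqrt a$, $y_0=1/(2p)$ and $y_1=(y_0^2+E/p)^{1/2}>y_0$. Then $4y^2\dot y^2=p\,(y_1^2-(y-y_0)^2)$. The function $a$ increases to a nondegenerate maximum and decreases symmetrically, so
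\[
y=y_0+y_1\cos\tau,\qquad dz=\frac{2y}{\sqrt p}\,d\tau,\qquad|\tau|\le\bar\tau,
\]
where $\bar\tau\in(\pi/2,\pi)$ is defined by $c:=-\cos\bar\tau=y_0/y_1$. With $s=\sin\bar\tau$ we have $E=y_1s^2/(2c)$. The identity $\int_Iy\,dz=E\int_Idz$ becomes
\[
\Big(c^2+\frac12\Big)\bar\tau+\frac32cs=\frac{s^2}{2c}(c\bar\tau+s),\qquad\text{that is,}\qquad3c^3\bar\tau=s(1-4c^2).
\]
This is the equation $\sin3\bar\tau=3\bar\tau\cos^3\bar\tau$. As $\bar\tau$ runs through $(\pi/2,\pi)$, the quantity $3c^3\bar\tau$ increases from $0$, while $s(1-4c^2)$ decreases from $1$ to $0$ and is then negative. So there is exactly one solution, and $\bar\tau=\tau_*$. The condition $z(\bar\tau)=1$ reads $p^{3/2}=\bar\tau+s/c$. Hence $p=p_*$ and $a=a_*$.

If $2\mu\le p_*$, the constant $2\mu$ belongs to $\Pp$. Then \eqref{e:dual} gives $g(\mu)\ge2\mu$, and the empty family gives equality. If $2\mu>p_*$, a single profile with $\Cc(a)<2\mu\int a$ and a small density give $g(\mu)<2\mu$.
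\end{proof}

\subsection{The limit $\mu\to\infty$}
Fix a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[8,\infty)$. For $j\ge2$ let $\Theta_j(z)=\Theta(8^j(1-|z|))$. For $j\ge3$ we define the \emph{$j$-th generation} by
\begin{equation}\label{e:generation}
n^{(j)}=16^j,\qquad a^{(j)}=16^{-j}(\Theta_j-\Theta_{j-1}).
\end{equation}
The profile $a^{(j)}$ is nonnegative and vanishes unless $8^{-j}<1-|z|<8^{2-j}$. It satisfies $n^{(j)}\Cc(a^{(j)})\lesssim2^{-j}$.

\begin{lemma}\label{lem:infty}
We have $g(\infty)<\infty$, and $J_0(\Theta_j)\le g(\infty)+C2^{-j}$ for all $j\ge2$.
\end{lemma}
\begin{proof}
Summing the generations shows that $J_0(\Theta_j)$ is bounded. Since $\Theta_j\to1$ in $L^2$, we get $g(\infty)=J(1)<\infty$.

Let $h=8^{-j}$ and $\lambda=1-16h$. Let $\varrho$ be a standard mollifier at scale $h$, supported in $[-h,h]$, and set $\Xi=\chi_{(-\lambda,\lambda)}*\varrho$. The function $\Theta_j-\Xi$ is nonnegative and vanishes unless $h\le1-|z|\le17h$, and its derivative is $O(1/h)$. Representing it by one profile with density $h^{-4/3}$, we find $J_0(\Theta_j-\Xi)\lesssim h^{1/3}=2^{-j}$.

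Take $\phi_k\to1$ in $L^2(I)$ with $J_0(\phi_k)\to J(1)$. By \eqref{e:scaling}, replacing $\phi_k$ by $\phi_k(\cdot/\lambda)$ does not increase the cost. Taking a convex combination of translates by at most $h$ does not increase it either. Now $\phi_k(\cdot/\lambda)*\varrho\to\Xi$ in $C^1$. Approximating the convolutions by Riemann sums, we obtain smooth functions $\psi_k\to\Xi$ in $C^1$, supported in $\{\Theta_j=1\}$, with $\limsup J_0(\psi_k)\le J(1)$. For $s\in(0,1)$ write
\[
\Theta_j=(1-s)\psi_k+(1-s)(\Theta_j-\Xi)+s\Big[\Theta_j+\frac{1-s}s(\Xi-\psi_k)\Big].
\]
For large $k$ the bracket is a nonnegative profile, and it converges to $\Theta_j$ in $C^1$. Therefore $J_0(\Theta_j)\le J(1)+C2^{-j}+s\,\Cc(\Theta_j)$. We conclude by letting $s\to0$.
\end{proof}

\section{Lower bound}\label{sec:lower}
The goal of this section is to prove Theorem \ref{th:field}-1, Theorem \ref{th:shape}, and all of Theorem \ref{th:energy} except the upper bound. We keep the notation of Section \ref{sec:apriori}, and a bar denotes the mean over a slice. Terms $o(1)$ tend to zero as $\eps,\delta\to0$, uniformly in $L\ge T$ and in the configuration. Set
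\[
R_-=\Lambda r_0,\qquad R_+=\frac{r_0}{\Lambda\sqrt{\delta+\eta}},\qquad t=\frac{\eta}{\Lambda(\delta+\eta)} .
\]
By \eqref{e:relations}, $R_+\le2\Lambda^{-3/2}\to0$. Since $\delta+\eps^{2/3}\le\delta+\eta\le\Lambda^{1/3}(\delta+\eps^{2/3})$, we also have
\begin{equation}\label{e:log}
\log(R_+/R_-)=(1+o(1))\Lambda/2 .
\end{equation}
For $R\le R_+$ and $x'\in\T_\ell$, we describe the content of a vertical cylinder by
\[
a_{x'}(z)=\frac{|S_z\cap D_R(x')|}{\pi r_0^2},\qquad\tilde a_{x'}(z)=-\frac1{\pi r_0^2}\int_{D_R(x')}Y_3(y',z)\,dy' .
\]
We average over the axis with the weight $\langle\,\cdot\,\rangle=(r_0/R)^2\int_{\T_\ell}\cdot\;dx'$. With this normalization, $\langle a(z)\rangle=|S_z|$.

\begin{proposition}\label{prop:lower}
Fix $\gamma\in(0,1)$ and $K\ge1$, and let $\eps,\delta>0$ be small enough. For every admissible configuration there is $R\in[R_-,R_+]$, independent of $\gamma$ and $K$, such that
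\begin{equation}\label{e:lower}
\ell^2(\F-2\delta^2)\ge(1-\gamma)\eta\langle\Cc_K(a,\tilde a)\rangle+\frac{c_\gamma}2\int W+(1-t)\ell^2\int_I\bar m^2\,dz-2\Big(\delta+\frac\eta\Lambda\Big)\int m .
\end{equation}
\end{proposition}
\begin{proof}
We estimate the three terms of $\Cc_K$.

Since $\diverg Y=0$, we have $\pi r_0^2\,\dot{\tilde a}=\chi_{D_R}*\diverg'Y'$. The Fourier transform of $\chi_{D_R}$ is $2\pi RJ_1(R|k|)/|k|$, where $J_1$ is the Bessel function. Let $Y'_k$ be the horizontal Fourier components of $Y'$. Plancherel's identity and \eqref{e:relations} give
\[
\eta\Big\langle\int_\R\dot{\tilde a}^2\,dz\Big\rangle\le\Lambda\sum_{k\ne0}J_1(R|k|)^2\,\|Y'_k\|_{L^2}^2 .
\]
In particular $\tilde a_{x'}\in H^1(\R)$ for a.e.\ $x'$. Because $\int_0^\infty J_1(s)^2\,ds/s=1/2$, the integral of the right-hand side against $dR/R$ is at most $\frac\Lambda2\int|Y'|^2$. By \eqref{e:log} we can therefore choose $R\in[R_-,R_+]$, depending only on $Y'$, such that
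\begin{equation}\label{e:kin}
\eta\Big\langle\int_\R\dot{\tilde a}^2\,dz\Big\rangle\le(1+o(1))\int|Y'|^2 .
\end{equation}

Next, for a.e.\ $x'$ the isoperimetric inequality in the plane gives
\[
2\pi r_0\sqrt{a_{x'}(z)}\le P(S_z;D_R(x'))+\mathcal H^1(S_z\cap\partial D_R(x')).
\]
The integral in $x'$ of the right-hand side is $\pi R^2P(S_z)+2\pi R|S_z|$. Using \eqref{e:relations} and $R\ge R_-$, we find
\begin{equation}\label{e:per}
\eta\langle\sqrt{a(z)}\rangle\le\eps P(S_z)+\frac\eta\Lambda|S_z| .
\end{equation}

Finally, $\pi r_0^2(a-\tilde a)=\chi_{D_R}*(\chi+Y_3)$. By Young's inequality for convolutions, $R\le R_+$ and \eqref{e:mchi},
\begin{equation}\label{e:pen}
\eta\Big\langle\int_\R(a-\tilde a)^2\,dz\Big\rangle\le\eta\frac{R^2}{r_0^2}\int(\chi+Y_3)^2\le\frac{2t}\Lambda\int\Big((Y_3+m)^2+\frac W{c_\gamma}\Big).
\end{equation}

By \eqref{e:mchi} we also have $|S|\le2\int m+\frac2{c_\gamma}\int W$. We add \eqref{e:kin}, the integral of \eqref{e:per} and $K$ times \eqref{e:pen}, and we multiply by $1-\gamma$. For small $\eps$ and $\delta$ this gives
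\[
(1-\gamma)\eta\langle\Cc_K\rangle\le(1-\gamma)\eps\int_IP(S_z)\,dz+\int|Y'|^2+t\int(Y_3+m)^2+\frac{c_\gamma}2\int W+\frac{2\eta}\Lambda\int m .
\]
By Jensen's inequality, $\int(Y_3+m)^2\ge\ell^2\int_I\bar m^2$. The claim now follows from \eqref{e:apriori}.
\end{proof}

\begin{corollary}\label{cor:lower}
Let $p\in\Pp$ be bounded, let $\theta>0$ and set $q=p-\theta$. There is $\gamma\in(0,1)$ such that, for small $\eps,\delta>0$, every admissible configuration satisfies
\begin{equation}\label{e:cor}
\F-2\delta^2\ge\int_I(1-t)\bar m^2+(\eta q-2\delta)\bar m+\frac{c_\gamma}4\overline W\,dz .
\end{equation}
\end{corollary}
\begin{proof}
Let $M=\|p\|_\infty+1$ and choose $\gamma<\min\{1,\theta/(2M)\}$. Take $K$ as in \eqref{e:relaxed}. By \eqref{e:mchi},
\[
(1-\gamma)\langle\Cc_K\rangle\ge(1-\gamma)\int(p-\gamma)\chi\ge\int(p-2M\gamma)m-\frac M{c_\gamma\gamma}\int W .
\]
We insert this in \eqref{e:lower} and use that $\eta\to0$ and $\Lambda\to\infty$.
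\end{proof}

\begin{proof}[Proof of Theorem \ref{th:field}-1]
If $\delta\le0$, then \eqref{e:apriori} gives $\F\ge2\delta^2$, with equality only if $W$, the perimeter term, $Y'$ and $Y_3+m$ all vanish. In that case $m$ has zero mean on slices, so the configuration is normal.

If $0<\delta\lesssim(\eps^2|\log\eps|)^{1/3}$, then $\Lambda=(\frac23+o(1))|\log\eps|$. Therefore
\begin{equation}\label{e:Cstar}
C_*(\eps^2|\log\eps|)^{1/3}=(1+o(1))\,p_*\eta/2 .
\end{equation}
The assumption thus implies $2\delta\le(p_*-2\theta)\eta$ for some fixed $\theta>0$ and all large $T$. By Proposition \ref{prop:threshold}, the constant $p_*$ belongs to $\Pp$. Corollary \ref{cor:lower} then gives $\F-2\delta^2\ge\theta\eta\int_I\bar m$, which is positive unless $u=0$. Among configurations with $u=0$, only the normal ones minimize \eqref{e:GL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:energy}]
We may assume that $\mu\to\mu_\infty\in[0,\infty]$. If $\mu_\infty=0$, the argument above gives $\inf\F=2\delta^2=\delta\eta g(\mu)$. Let $\mu_\infty>0$. The bound $\inf\F\le(g(\mu_\infty)+o(1))\delta\eta$ is Proposition \ref{prop:upper} below.

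For the lower bound, we complete the square in \eqref{e:cor}. Since $t\delta^2\le\delta\eta/\Lambda$ and $\eta\lesssim\delta$, we get
\begin{equation}\label{e:square}
\frac\F{\delta\eta}\ge\int_Iq-\frac{q^2}{4\mu}\,dz+(1-t)\mu\int_I\Big(\frac{\bar m}\delta-\frac{1-q/(2\mu)}{1-t}\Big)^2dz+\frac{c_\gamma}{4\delta\eta}\int_I\overline W\,dz-o(1).
\end{equation}
By \eqref{e:dual} and the density of bounded functions in $\Pp$, we can choose $p$ and $\theta$ so that the limit of the first integral is as close to $g(\mu_\infty)$ as we wish. If $\mu_\infty<\infty$, we do so with $q$ close to $p_{\mu_\infty}$ in $L^2$. This proves the asymptotics of $\inf\F$.

For almost minimizers, the second term in \eqref{e:square} is then arbitrarily small in the limit. Hence $\bar m/\delta$ is arbitrarily close to $\psi_{\mu_\infty}$ in $L^2$. The third term is bounded, so $\int_I\overline W=o(\delta)$. By \eqref{e:mchi}, $\|\bar m-\overline{\rho^2}\|_{L^1}=o(\delta)$, and the second claim follows.
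\end{proof}

\begin{proof}[Proof of Theorem \ref{th:shape}]
Let $\Delta(a)=\min\{\|a\|_{L^1},\|a-a_*\|_{L^1}\}$, and fix $\theta>0$. There is $c_\theta>0$ such that, for all large $K$,
\begin{equation}\label{e:stab}
\Delta(a)>\theta\int a\quad\Longrightarrow\quad\Cc_K(a,\tilde a)\ge(p_*+c_\theta)\int a .
\end{equation}
Otherwise Lemma \ref{lem:compact} would produce a minimizer of $\Cc(a)/\int a$ different from $a_*$, against Proposition \ref{prop:threshold}.

Given $\gamma\in(0,1/2)$, choose $K$ so that \eqref{e:stab} holds, and so that \eqref{e:relaxed} holds with $p=p_*$. Take $R$ from Proposition \ref{prop:lower}. Since $\F\le2\delta^2$ and $2\delta=(p_*+o(1))\eta$, estimate \eqref{e:lower} gives
\[
(1-\gamma)\eta\langle\Cc_K\rangle+\frac{c_\gamma}2\int W\le(p_*+o(1))\eta\int m .
\]
Thus $\int W=o(\int m)$. By \eqref{e:mchi}, the $L^1$ distances between $\chi$, $m$ and $\rho^2$ are $o(|S|)$. It follows that
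\[
\Big\langle\Cc_K(a,\tilde a)-(p_*-\gamma)\int a\Big\rangle\le(C\gamma+o(1))|S| .
\]
The integrand is nonnegative, and by \eqref{e:stab} it is at least $c_\theta\int a$ wherever $\Delta(a)>\theta\int a$. As $\Delta(a)\le\int a$ and $\langle\int a\rangle=|S|$, we obtain
\[
\langle\Delta(a)\rangle\le(\theta+C\gamma/c_\theta+o(1))|S| .
\]
The function $\Delta$ is $1$-Lipschitz in $L^1$, so replacing $\chi$ by $\rho^2$ in the definition of $a_{x'}$ changes both sides by $o(|S|)$. The resulting quantities do not depend on $\gamma$ or $\theta$. We conclude by letting $\gamma\to0$ and then $\theta\to0$.
\end{proof}

\section{Upper bound}\label{sec:upper}
The goal of this section is to prove the following proposition and Theorem \ref{th:field}-2. We return to the original units of length.

\begin{proposition}\label{prop:upper}
Assume that $L\ge T\to\infty$, $0<\delta\to0$ and $\mu\to\mu_\infty\in(0,\infty]$. Then there are admissible configurations with $\F\le(g(\mu_\infty)+o(1))\,\delta\eta$.
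\end{proposition}
\begin{proof}
Fix $\gamma>0$ and a wall $(\hat\rho,\hat Q)$ as in \eqref{e:cutwall}. By a diagonal argument, it is enough to reach $g(\mu_\infty)+C\gamma$ with $C$ independent of $\gamma$.

\medskip
\emph{\textbf{Step 1: the profiles.}}
If $\mu_\infty<\infty$, we take a finite family $(n_i,a_i)$ which is optimal for $g(\mu_\infty)$ up to $\gamma$. We call its members the \emph{main families}.

If $\mu_\infty=\infty$, we fix $j_0\ge2$ with $2^{-j_0}\le\gamma$. By Lemma \ref{lem:infty}, there are main families with $\sum n_ia_i=\Theta_{j_0}$ and cost at most $g(\infty)+C\gamma$. We add the generations \eqref{e:generation} with $j_0<j\le N$, where $N$ is the least integer such that $8^{-N}\mu\le\gamma$. The total sum is then $\Theta_N$.

In both cases the full family and $\psi=\sum_in_ia_i$ satisfy
\begin{equation}\label{e:family}
\sum_in_i\Cc(a_i)+\mu\int_I(\psi-1)^2\,dz\le g(\mu_\infty)+C\gamma+o(1).
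\end{equation}
We may assume that all main families have the same density $4^{-k}$. Indeed, we can replace $(n_i,a_i)$ by $M_i=\lceil4^kn_i\rceil$ copies of $(4^{-k},4^kn_ia_i/M_i)$. This preserves $\psi$, and it changes the cost by less than $\gamma$ if $k$ is large. From now on, implicit constants may depend on $\gamma$, on the wall and on the main families.

\medskip
\emph{\textbf{Step 2: the needles.}}
For $r_1=(1+o(1))r_0$ set
\[
R_i(z)=Tr_1\sqrt{a_i(z/T)},\qquad d_i=Tr_1\sqrt{\frac\pi{\delta n_i}},\qquad\text{so that}\qquad\frac{\pi R_i^2}{d_i^2}=\delta n_ia_i .
\]
We have $r_0^2/\delta=4/(\mu\Lambda)\to0$ and $L\ge T$, and the ratios of the $d_i$ are powers of $2$. Hence we can choose $r_1$ so that all the $L/d_i$ are integers.

The needles of family $i$ have radius $R_i(z)$ and vertical axes through the points of $d_i(\Z^2+\xi_i)$. We take $\xi_i=(\frac12,\frac12)$ for the generations, and distinct points of $(0,1)^2$ with irrational coordinates for the main families.

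We call generation $j$ \emph{active} at height $z$ if $8^{-j}<1-|z|/T<8^{2-j}$. The main families are active if $|z|<T$ when $\mu_\infty<\infty$, and if $1-|z|/T>8^{-j_0}$ when $\mu_\infty=\infty$. Inactive families have $R_i(z)=0$. At a given height, the active families are either the main ones and possibly generation $j_0+1$, or at most two consecutive generations. Their axes are distinct and form a periodic pattern. Up to scaling, only finitely many such patterns occur.

Let $\lambda(z)=1$ if the main families are active. Otherwise let $\lambda(z)=8^{-j}$, where $j$ is the last active generation. The local radius, slope and spacing are
\[
r=Tr_1\lambda^{2/3},\qquad v=\frac r{T\lambda},\qquad d=\frac r{\sqrt\delta}.
\]
Recall that $|(\sqrt a)^{\cdot}|^2\le\|\ddot a\|_\infty/2$ for smooth nonnegative $a$. Thus the active families satisfy $R_i\lesssim r$, $|\dot R_i|\lesssim v$ and $d_i\sim d$. Since $\eps T$ is constant, $Tr_1\sim1/\eta$ and $\lambda\gtrsim1/\mu$, we have
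\begin{equation}\label{e:orders}
r\gtrsim\frac1\delta,\qquad v^2r\sim\frac1\Lambda,\qquad\int\frac\delta r\,dz\lesssim\delta\eta T .
\end{equation}
The last integral is over the heights at which some family is active. A slice contains of the order of $L^2\delta/r^2$ needles. By \eqref{e:orders}, an error of size $o(r)$ per needle and per unit height therefore contributes $o(\delta\eta)$ to $\F$.

\medskip
\emph{\textbf{Step 3: the fields.}}
Let $\omega=1-\hat Q'/H_c$. For a needle of family $i$, let $s$ be the distance to its axis and set $\alpha_i(z)=\int_{\R^2}\omega(s-R_i(z))\,dx'$. Then
\[
\alpha_i=\pi R_i^2+O(R_i),\qquad\dot\alpha_i=(2\pi R_i+O(1))\dot R_i .
\]
Define
\[
\Phi=\sum_i\frac{\alpha_i}{d_i^2}=\delta\psi(z/T)+O(\delta/r),\qquad H(z)=\frac b{1-\Phi},\qquad B_3=H(z)\Big(1-\sum_{\text{needles}}\omega(s-R_i)\Big).
\]
The function $B_3$ is Lipschitz, has mean $b$ on every slice, and equals $b$ where no family is active. Moreover $|H-H_c|\lesssim\delta$ and $|\dot H|\lesssim\delta v/r$.

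Choose $c>0$ so small that the closed discs of radius $cd$ around the active axes are disjoint. Since $r/d\to0$, these discs contain the needles. In such a disc we use the azimuthal potential
\[
A^0=\mathsf A(s,z)\,e_\theta,\qquad\mathsf A(s,z)=\frac{H(z)}s\int_0^s\big(1-\omega(s'-R_i)\big)s'\,ds',
\]
and we set $B'=-\partial_z\mathsf A\,e_s$. Then $B=\nabla\times A^0$ there. Differentiating under the integral, we find
\begin{equation}\label{e:Bprime}
|B'|\lesssim v\quad\text{for }s\le cd,\qquad B'=\Big(\frac{H\dot\alpha_i}{2\pi s}+O(\sqrt\delta\,v)\Big)e_s\quad\text{for }R_i\le s\le cd .
\end{equation}

In the rest of the slice we let $B'$ be the periodic gradient field with $\diverg'B'=-\dot H$ whose normal component on the circles $\{s=cd\}$ matches the one just defined. This Neumann problem is solvable because $\partial_zB_3$ has zero mean. Its boundary data and $d|\dot H|$ are $O(\sqrt\delta\,v)$. Only finitely many geometries occur up to scaling, so the energy of this part of $B'$ is $O(\delta v^2d^2)=O(v^2r^2)$ per needle. Where no family is active we set $B'=0$.

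The field $B$ is periodic, locally square integrable and divergence free in $\R^3$. Hence $B=\nabla\times A$ for some $A\in H^1_{\rm loc}$. Consider an axis and a maximal interval of heights on which its family is active. The corresponding needle lies in a circular cylinder in which $B=\nabla\times A^0$. In this cylinder $A=A^0+\nabla\varphi$ for some $\varphi\in H^1$, and we set
\begin{equation}\label{e:u}
u=\hat\rho(s-R_i(z))\,e^{i\varphi}.
\end{equation}
Outside the needles we set $u=0$. The pair $(u,A)$ is admissible, and $|\nabla_Au|^2=|\nabla\rho|^2+\rho^2\mathsf A^2$ in the needles.

\medskip
\emph{\textbf{Step 4: the energy.}}
We evaluate \eqref{e:split} slice by slice. Outside the needles,
\[
e=(H-H_c)^2=H_c^2\frac{(\Phi-\delta)^2}{(1-\Phi)^2}\le(1+o(1))H_c^2\delta^2(\psi-1)^2+o(\delta/r),
\]
and the last term is absent where no family is active.

Inside a needle, $e=0$ for $s\le R_i-w$. In the layer $R_i-w\le s\le R_i$, an integration by parts gives
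\[
\mathsf A=\frac H{H_c}\Big(\hat Q(s-R_i)-\frac1s\int_0^s\hat Q(s'-R_i)\,ds'\Big)=\hat Q(s-R_i)+O\Big(\delta+\frac1{1+R_i}\Big),
\]
while $B_3=\hat Q'(s-R_i)+O(\delta)$. By \eqref{e:cutwall}, the section of one needle thus contributes
\[
\int e+|(\nabla_Au)_3|^2\,dx'\le2\pi R_i(\sigma+\gamma)+O(1+\delta r+v^2r)=2\pi R_i(\sigma+\gamma)+o(r).
\]

For the horizontal field, we use the first estimate in \eqref{e:Bprime} for $s\le Cr$ and the second one for $Cr\le s\le cd$. Including the Neumann part, the contribution of one needle is at most
\[
\frac{H^2\dot\alpha_i^2}{2\pi}\log\frac dr+O(v^2r^2)=H_c^2\frac\Lambda{4\pi}(2\pi R_i\dot R_i)^2+o(r).
\]
Here we used \eqref{e:orders} and $\log(d/r)=\frac12|\log\delta|=(1+o(1))\Lambda/2$, which holds because $\delta\gtrsim\eta\ge\eps^{2/3}$.

By \eqref{e:relations} and $\sigma=H_c^2\eps T$,
\[
\frac1{d_i^2}\Big(2\pi R_i\sigma+H_c^2\frac\Lambda{4\pi}(2\pi R_i\dot R_i)^2\Big)=(1+o(1))H_c^2\,\delta\eta\,n_i\big(\sqrt{a_i}+\dot a_i^2\big)(z/T).
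\]
Summing over the needles and integrating in $z$, we arrive at
\[
\frac\F{\delta\eta}\le\Big(1+\frac\gamma\sigma\Big)\Big(\sum_in_i\Cc(a_i)+\mu\int_I(\psi-1)^2\,dz\Big)+o(1).
\]
Together with \eqref{e:family}, this concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:field}-2]
First let $\delta=(C_*+\gamma)(\eps^2|\log\eps|)^{1/3}$. By \eqref{e:Cstar}, $\mu$ converges as $T\to\infty$ to a limit $\mu_\infty>p_*/2$. Proposition \ref{prop:threshold} gives $g(\mu_\infty)<2\mu_\infty$. For large $T$ and all $L\ge T$, the configuration constructed above therefore has $\F<2\delta^2$, that is, $GL<H_c^2|\Omega|$.

Any smaller field is of the form $\beta b$ with $0\le\beta<1$. We replace $A$ by $\beta A$, and $\varphi$ by $\beta\varphi$ in \eqref{e:u}. This leaves $\rho$ unchanged and multiplies $j$ and $B-be_3$ by $\beta$, so it does not increase \eqref{e:GL}. The energy $H_c^2|\Omega|$ of the normal state does not depend on the field, and the claim follows.
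\end{proof}

\begin{thebibliography}{99}
\bibitem{andrew} E.~R. Andrew, \emph{The intermediate state of superconductors. III}, Proc. Roy. Soc. London Ser. A 194 (1948), 98--112.
\bibitem{bogo} E.~B. Bogomol'nyi, \emph{The stability of classical solutions}, Sov. J. Nucl. Phys. 24 (1976), 449--454.
\bibitem{CHMO} S.~J. Chapman, S.~D. Howison, J.~B. McLeod, J.~R. Ockendon, \emph{Normal/superconducting transitions in Landau--Ginzburg theory}, Proc. Roy. Soc. Edinburgh Sect. A 119 (1991), 117--124.
\bibitem{CCKO} R. Choksi, S. Conti, R.~V. Kohn, F. Otto, \emph{Ground state energy scaling laws during the onset and destruction of the intermediate state in a type I superconductor}, Comm. Pure Appl. Math. 61 (2008), 595--626.
\bibitem{CKO} R. Choksi, R.~V. Kohn, F. Otto, \emph{Energy minimization and flux domain structure in the intermediate state of a type-I superconductor}, J. Nonlinear Sci. 14 (2004), 119--171.
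\bibitem{CGOS} S. Conti, M. Goldman, F. Otto, S. Serfaty, \emph{A branched transport limit of the Ginzburg-Landau functional}, J. \'Ec. polytech. Math. 5 (2018), 317--375.
\bibitem{COS} S. Conti, F. Otto, S. Serfaty, \emph{Branched microstructures in the Ginzburg-Landau model of type-I superconductors}, SIAM J. Math. Anal. 48 (2016), 2994--3034.
\bibitem{CGZ} A. Cosenza, M. Goldman, A. Zilio, \emph{A $\Gamma$-convergence result for 2D type-I superconductors}, arXiv:2504.19587 (2025).
\bibitem{DG} A.~T. Dorsey, R.~E. Goldstein, \emph{Shapes of flux domains in the intermediate state of type-I superconductors}, Phys. Rev. B 57 (1998), 3058--3072.
\bibitem{FdL} C. Fefferman, R. de la Llave, \emph{Relativistic stability of matter. I}, Rev. Mat. Iberoamericana 2 (1986), 119--213.
\bibitem{FH} S. Fournais, B. Helffer, \emph{Spectral Methods in Surface Superconductivity}, Birkh\"auser, 2010.
\bibitem{landau} L.~D. Landau, \emph{On the theory of the intermediate state of superconductors}, J. Phys. USSR 7 (1943), 99--107.
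\bibitem{tinkham} M. Tinkham, \emph{Introduction to Superconductivity}, 2nd ed., McGraw-Hill, 1996.
\end{thebibliography}

\end{document}
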